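\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{times}

\title{Quantified Linear Equations Are Approximation Resistant\\ on True Instances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{example}[theorem]{Example}

\newenvironment{pf}{\noindent\textbf{Proof.}}{\hfill$\Box$\vspace{2mm}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\cons}{\mathcal{C}}
\newcommand{\csp}{\mathsf{CSP}}
\newcommand{\gap}{\mathsf{Gap}}
\newcommand{\lin}{\mathsf{Lin}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\agr}{\mathsf{agr}}
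\newcommand{\enc}{\mathsf{Enc}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\unsat}{\mathsf{unsat}}
\newcommand{\np}{\mathsf{NP}}
\newcommand{\bpp}{\mathsf{BPP}}
\newcommand{\pspace}{\mathsf{PSPACE}}

\begin{document}

\maketitle

\begin{abstract}
In existentially restricted quantified constraint satisfaction, the
universal variables select constraints and the existential variables must
satisfy them. We study the approximate version of this problem in which the
universal variables are set at random and a circuit makes the selection. For
equations $x+y+z=b$ modulo a prime $p$, we prove that it is PSPACE-hard to
distinguish true formulas from formulas on which no strategy succeeds with
probability above $1/p+\varepsilon$. The constant $1/p$ is optimal, and under
bounded alternation the problem is in randomized polynomial time. As a
consequence, PSPACE has interactive oracle proofs with perfect completeness
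and soundness $1/2+\varepsilon$ whose verifier tests the parity of three bits.
Without interaction, three non-adaptive queries and perfect completeness
cannot give soundness below $5/8$, even for NP, unless $\np\subseteq\bpp$.
\end{abstract}

\section{Introduction}

\subsection{Background}

Which algorithms for the \emph{constraint satisfaction problem (CSP)} remain
useful when universal quantifiers are added? Chen~\cite{chen} introduced
\emph{existentially restricted quantified constraint satisfaction} to study
this question. In his model the constraints come from a fixed language and
apply only to existential variables, while the universal variables decide
which constraints are in force. He showed that several tractable languages,
among them linear equations over a finite field, stay in coNP as long as the
number of quantifier alternations is bounded. He asked how such languages
behave under unbounded alternation.

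For exact satisfaction, the answer is now known to be PSPACE-completeness, even
for very weak languages~\cite{bbcjk,zhuk}. Those reductions provide no gap.
They leave open the possibility that the formulas which are false on a
noticeable fraction of the universal player's choices are easy to recognize.

The approximate question is best posed as a game against
Nature~\cite{papadimitriou}: the universal variables are set at random, and the
existential player maximizes the probability of success. Condon, Feigenbaum,
Lund and Shor~\cite{cfls} proved that for clauses this probability is
PSPACE-hard to approximate within some constant. In current terminology, such
games are public-coin \emph{interactive oracle proofs
(IOPs)}~\cite{bcs,rrr}, the many-round generalization of probabilistically
checkable proofs (PCPs). Arnon, Chiesa and Yogev~\cite{acy} have developed this
connection further.

Linear equations have a special place in the theory of approximation.
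H{\aa}stad~\cite{hastad01} showed that on \emph{almost} satisfiable systems of
three-variable equations it is NP-hard to beat a random assignment. On
satisfiable systems, Gaussian elimination finds a solution. This algorithm
limits what PCPs can do. Combining it with semidefinite programming,
Zwick~\cite{zwick} satisfies $5/8$ of the constraints of any satisfiable
Boolean CSP of arity three. Thus a PCP for NP that reads three bits
non-adaptively, and always accepts correct proofs, has soundness at least $5/8$
unless $\np\subseteq\bpp$. This bound is tight~\cite{hastad14}. Arnon,
Bhangale, Chiesa and Yogev~\cite{abcy} carry limitations of this kind over to
IOPs with few rounds.

\subsection{Linear Equations under Unbounded Alternation}

We show that unbounded alternation removes the whole advantage of Gaussian
elimination. Consider a game in which a prover and Nature take turns. The prover
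assigns elements of $\F_p$ to variables, and Nature tosses coins in public. At
the end a given circuit reads the coins and names one equation $x+y+z=b$. The
prover wins if the equation holds. Playing at random wins with probability
$1/p$. Our main result is the following (Theorem~\ref{thm:main}).

\begin{quote}
\emph{For every prime $p$ and every $\varepsilon>0$, it is PSPACE-hard to
distinguish games that the prover can always win from games in which every
strategy wins with probability at most $1/p+\varepsilon$.}
\end{quote}

This determines the approximability of quantified linear equations when the
selection is made by a circuit. The counterpart of the theorem for ordinary
systems of equations is false unless $\mathsf{P}=\pspace$, so the theorem is
more than a PSPACE version of a known NP-hardness result.

For $p=2$ it gives an IOP for PSPACE with three non-adaptive one-bit queries,
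perfect completeness and soundness $1/2+\varepsilon$. Interaction therefore
breaks the $5/8$ barrier. To our knowledge, no IOP with these query parameters
and soundness below $5/8$ was known even for NP.

The theorem also applies beyond equations. Every constraint language that
contains equality and lacks bounded width has a PSPACE-hard gap on true
instances, whether or not its CSP is tractable (Theorem~\ref{thm:width}).

\subsection{Overview of results}

The proof has to keep every test linear, and it has to reduce the soundness
error while respecting the order of play.

We begin with an interactive proof for PSPACE whose verifier checks only linear
equations in the prover's messages (Section~\ref{sect:claims}). The checks of
the sumcheck protocol~\cite{lfkn} are linear, but those of the usual protocols
for PSPACE~\cite{shamir,shen} multiply two values supplied by the prover. We
avoid this by working with \emph{scaled claims} $y=f(u)\cdot x$, in which the
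prover supplies both $x$ and $y$. A product becomes a composition of two such
claims, and several claims can be merged into one. The merging uses curves, as
in~\cite{lfkn}, and random linear combinations, as in Pietrzak's halving
protocol~\cite{pietrzak}. We schedule the merging so that the protocol is sound
as soon as the prover is held to its messages in \emph{any} $n$ of the $T$
rounds, where $T$ may be much larger than $n$. Arnon, Chiesa and
Yogev~\cite{acy} obtain a similar property for logarithmically many rounds by
running a copy of a protocol on each subset of the rounds of a given size. Our
schedule has polynomial cost.

We then turn this protocol into a proof system with constantly many queries
that remains sound when the prover may give each variable a short \emph{list}
of values (Section~\ref{sect:proof-system}). Soundness against lists appears
for ordinary CSPs in the work of Barto and Kozik~\cite{bk22}. Our tools here
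are a linear PCP of proximity and a variant of an argument of Feige and
Kilian~\cite{fk}.

For PCPs, the next step would be parallel repetition. Here a tuple of variables
from different copies of the game would have to be assigned at a moment when
each copy has reached exactly the right round, and a single order of play
contains few such moments. We instead \emph{substitute} a whole game for each
variable of another game (Section~\ref{sect:substitution}). If the outer game
is sound against lists, each substitution lowers the error by a fixed amount.
The result is a linear Label Cover problem with arbitrarily small error.

Finally, a Hadamard code test reduces to three variables per equation
(Section~\ref{sect:applications}). Since the labels are linear, the test needs
no noise, and perfect completeness is preserved.

\section{Preliminaries}

\subsection{Definitions}

We fix a prime $p$ and write $\F=\F_p$. We write $[k]=\{1,\dots,k\}$. Distances
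between vectors are relative Hamming distances, and the distance to the empty
set is $1$. A \emph{constraint language} $\Gamma$ is a finite set of relations
on a finite domain $D$.

\begin{definition}
A \emph{succinct formula} over $\Gamma$ is an expression
$$\phi=\exists X_1\forall Y_1\cdots\exists X_t\forall Y_t\ \cons .$$
The variables in the blocks $X_i$ range over $D$, and those in the blocks $Y_i$
range over $\{0,1\}$. An assignment $r$ to $Y=Y_1\cup\dots\cup Y_t$ is a
\emph{play}. The circuit $\cons$ maps each play $r$ to one constraint
$\cons(r)$ over $\Gamma$ on the existential variables.
\end{definition}

In the terminology of~\cite{chen}, $\phi$ abbreviates the formula that has the
extended constraint $(Y=r)\Rightarrow\cons(r)$ for each play $r$. We call the
existential player the \emph{prover} and the universal player \emph{Nature}.

\begin{definition}
A \emph{strategy} gives the values of each block $X_i$ as a function of
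$Y_1,\dots,Y_{i-1}$. The \emph{value} $\val(\phi)$ is the maximum, over all
strategies, of the probability that $\cons(r)$ holds for a uniformly random
play $r$. The formula is \emph{true} if $\val(\phi)=1$.
\end{definition}

Private randomness does not help the prover, by averaging.

\begin{definition}
For $\theta<1$, the problem $\gap(\Gamma,\theta)$ is to distinguish true
succinct formulas over $\Gamma$ from those of value at most $\theta$. The
language $\lin_p$ consists of the relations $x+y+z=b$ on $\F$, for $b\in\F$.
\end{definition}

A polynomial-time reduction to $\gap(\Gamma,\theta)$ is the same thing as a
public-coin IOP of polynomial length, with perfect completeness and soundness
$\theta$, whose verifier applies a relation of $\Gamma$ to symbols that it
queries non-adaptively.

We will let Nature draw uniformly from finite sets whose sizes are computed
from its earlier draws. At the end of a reduction, each such draw can be
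replaced by a long string of bits, read as an integer modulo the size of the
set. This keeps true formulas true and changes the value by an exponentially
small amount. We will not mention it again.

\subsection{Affine games}

Our intermediate problems have larger domains and more general tests.

\begin{definition}
An \emph{affine game} of type $(s,q)$ is defined like a succinct formula,
except that the prover's variables range over $\F^s$, and the circuit maps each
play to a \emph{test} $(v_1,\dots,v_q;L)$. Here the $v_i$ are variables, not
necessarily distinct, and $L\subseteq(\F^s)^q$ is an affine subspace, possibly
empty. The game is \emph{true} if some strategy puts the values of
$(v_1,\dots,v_q)$ in $L$ on every play.
\end{definition}

We call $1,\dots,q$ the \emph{slots} of the test. We use two strong notions of
soundness.

\begin{definition}
An \emph{$\ell$-list strategy} is a strategy that gives each variable $v$ a set
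$\Lambda_v$ of at most $\ell$ values. It wins a play if $L$ meets
$\Lambda_{v_1}\times\dots\times\Lambda_{v_q}$. The \emph{$\ell$-list value} of
a game is the largest winning probability of such a strategy.
\end{definition}

\begin{definition}
The \emph{score} of an assignment $\sigma$ on a test $(v_1,\dots,v_q;L)$ is
$$\max_{\lambda\in L}\ \frac1q\,\bigl|\{i:\sigma(v_i)=\lambda_i\}\bigr| ,$$
or $0$ if $L$ is empty. The \emph{agreement value} $\agr(G)$ is the largest
expected score of a strategy for the game $G$.
\end{definition}

\section{Complexity}

This section records the upper bounds against which our results should be
read.

\begin{obs}
\label{obs:basic}
The value of a succinct formula can be computed in polynomial space, by
backward induction. If the formula is over $\lin_p$ and each of its equations
has three distinct variables, then its value is at least $1/p$.
\end{obs}

Under bounded alternation, the gap problem reduces to the ordinary CSP. The
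argument is a standard sampling of the game tree; compare~\cite{abcy}.

\begin{prop}
\label{prop:unroll}
Given $\varepsilon>0$ and a succinct formula $\phi$ over $\Gamma$ with $t$
universal blocks, one can sample an instance of $\csp(\Gamma)$ in time
$(|\phi|/\varepsilon)^{O(t)}$ with the following properties. If $\phi$ is true,
the instance is satisfiable. In any case, the largest fraction of its
constraints that can be satisfied is at most $\val(\phi)+\varepsilon$ in
expectation.
\end{prop}

\begin{pf}
Build a tree of depth $t$ in which each internal node has $B$ children, labelled
by independent moves of Nature. Give each internal node its own copy of the
corresponding existential block. Each leaf contributes the constraint of its
play, applied to the copies on its branch. A winning strategy satisfies this
instance.

Let $N$ be the number of existential variables and let
$\Delta=\sqrt{N\ln|D|/(2B)}$. Fix a node of height $j$, the moves leading to
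it, and values for the earlier existential variables. We claim that the expected
optimum of its subtree exceeds the value of the remaining game by at most
$j\Delta$. For each of the at most $|D|^N$ assignments to the block at the
node, the optima of the $B$ subtrees below it are independent, identically
distributed, and lie in $[0,1]$. By Hoeffding's lemma, the expected maximum over
these assignments of the amount by which the average exceeds its mean is at
most $\Delta$. The claim follows by induction on $j$. Choose $B$ so that
$t\Delta\le\varepsilon$.
\end{pf}

\begin{example}
\label{ex:bounded}
Suppose that $\csp(\Gamma)$ is in $\mathsf{P}$, as it is for $\Gamma=\lin_p$.
Then for every $\theta<1$, the restriction of $\gap(\Gamma,\theta)$ to a bounded
number of blocks can be solved in randomized polynomial time.

Now let $\Gamma$ be any Boolean language of arity three and let $\theta<5/8$.
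Running Zwick's algorithm on the sampled instance solves $\gap(\Gamma,\theta)$
in randomized time $|\phi|^{O(t)}$. Under the randomized exponential time
hypothesis, an IOP that beats $5/8$ for $3$-SAT on $n$ variables therefore
cannot have $o(n/\log n)$ rounds.
\end{example}

\section{Scaled Claims}
\label{sect:claims}

All our reductions start from a quantified Boolean formula $\Phi$ whose matrix
is in 3-CNF. We use its standard arithmetization. For a point $u$ and a
coordinate $j$, let $u^0$ and $u^1$ be the points obtained by setting $u_j$ to
$0$ and to $1$.

\begin{lemma}[\cite{shamir,shen}]
\label{lem:arith}
There are integers $n,m,d$, polynomial in $|\Phi|$, and $m$-variate polynomials
$f_0,\dots,f_n$ over $\F$ of total degree at most $d$ with the following
properties. The polynomial $f_0$ is the constant $1$ if $\Phi$ is true, and $0$
otherwise. The polynomial $f_n$ can be evaluated in polynomial time over
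extensions of $\F$. For each $i<n$ one can compute a coordinate $j$ and affine
functions $a,b,c$ of $u$ such that
\begin{equation}
\label{eq:rec}
f_i(u)=a\,f_{i+1}(u^0)+b\,f_{i+1}(u^1)+c\,f_{i+1}(u^0)f_{i+1}(u^1).
\end{equation}
\end{lemma}

\begin{pf}
Let $f_n$ be the product of the cubic polynomials that represent the clauses.
Eliminate the quantifiers from the inside out, using $(a,b,c)=(0,0,1)$ for
$\forall$ and $(1,1,-1)$ for $\exists$. Before each elimination, apply
$(a,b,c)=(1-u_j,u_j,0)$ for every $j$. These last operations make the
polynomial multilinear without raising its degree or changing its Boolean
values. Hence all degrees are at most $\max(\deg f_n,2m)$.
\end{pf}

Fix an integer $T$ and an extension field $\K$ of $\F$ with $|\K|\ge 3T$.

\begin{definition}
A \emph{claim of level $i$} is a triple $(u;x,y)\in\K^m\times\K\times\K$. It is
\emph{true} if $y=f_i(u)\,x$.
\end{definition}

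\begin{example}
Suppose that $f_i(u)=f_{i+1}(u^0)f_{i+1}(u^1)$. The claim $(u;x,y)$ of level
$i$ is true if and only if, for some $z$, the claims $(u^0;x,z)$ and
$(u^1;z,y)$ of level $i+1$ are true. No two values supplied by the prover are
multiplied.
\end{example}

The following \emph{step} turns $k\le T$ claims of level $i<n$ into one claim
of level $i+1$. It consists of one message from the prover, described in items
1 and 2, and one move of Nature.

\begin{enumerate}
\item For each input claim $(u;x,y)$, the prover sends $z_0,z_1,z_2\in\K$. The
verifier checks that $y=az_0+bz_1+cz_2$, with $a,b,c$ as in~(\ref{eq:rec}). It
forms the three claims
$$(u^0;x,z_0),\qquad (u^1;x,z_1),\qquad (u^1;z_0,z_2)$$
of level $i+1$. List all the claims so formed as $(v_j;x_j,y_j)$, $j\in[3k]$.

\item Let $\alpha_1,\dots,\alpha_{3k}$ be fixed distinct elements of $\K$, and
let $g:\K\to\K^m$ be the curve of degree less than $3k$ with
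$g(\alpha_j)=v_j$. The prover sends the coefficients of univariate polynomials
$P_1,\dots,P_{3k}$ of degree at most $3Td$. The verifier checks that
$P_j(\alpha_j)=y_j$ for all $j$.

\item Nature draws $\beta,\rho_1,\dots,\rho_{3k}\in\K$. The output claim is
$$\Bigl(g(\beta);\ \sum_j\rho_jx_j,\ \sum_j\rho_jP_j(\beta)\Bigr).$$
\end{enumerate}

\begin{lemma}
\label{lem:step}
If all input claims are true, some message passes the checks and makes the
output claim true for every move of Nature. If some input claim is false, then
for every message that passes the checks, the output claim is true with
probability at most $(3Td+1)/|\K|$.
\end{lemma}

\begin{pf}
In the first case, choose $z_0,z_1,z_2$ so that the claims formed in item 1 are
true, and let $P_j=x_j\cdot(f_{i+1}\circ g)$. The checks pass
by~(\ref{eq:rec}), and the output claim is true.

In the second case, (\ref{eq:rec}) and the check in item 1 show that some claim
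$(v_j;x_j,y_j)$ is false. Put $\Delta_j=P_j-x_j\cdot(f_{i+1}\circ g)$. For that
$j$ we have $\Delta_j(\alpha_j)\ne0$, so $\Delta_j(\beta)=0$ with probability
at most $3Td/|\K|$. The output claim is true exactly when
$\sum_j\rho_j\Delta_j(\beta)=0$. If some $\Delta_j(\beta)$ is nonzero, this has
probability $1/|\K|$.
\end{pf}

\begin{theorem}
\label{thm:base}
Given $\Phi$ and integers $T,S$ in unary, one can construct in polynomial time
a protocol with $T$ rounds as follows. In round $t$ the prover sends a vector
$w_t$ over $\F$ of prescribed length, and then Nature draws $r_t$. Each play
$r$ determines an affine space $W_r$ of transcripts $w=(w_1,\dots,w_T)$, whose
equations can be computed in polynomial time. Certain prefixes
$w_{\le t}=(w_1,\dots,w_t)$ are called \emph{lucky}, depending on
$r_1,\dots,r_t$, and the following hold, with $n$ as in Lemma~\ref{lem:arith}.
\begin{enumerate}
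\item[(a)] If $\Phi$ is true, some strategy achieves $w\in W_r$ on every play.
\item[(b)] For fixed $w_{\le t}$ and $r_1,\dots,r_{t-1}$, the probability over
$r_t$ that $w_{\le t}$ is lucky is at most $1/S$.
\item[(c)] If $\Phi$ is false and $w\in W_r$, then fewer than $n$ of the
prefixes $w_{\le1},\dots,w_{\le T}$ fail to be lucky.
\end{enumerate}
\end{theorem}

\begin{pf}
Choose $\K$ of polynomial size with $|\K|\ge Sn(3Td+1)$, and regard it as a
vector space over $\F$. The protocol keeps a list of claims for each level.
Initially, level $0$ holds $(0;1,1)$, which asserts that $\Phi$ is true, and
each other level holds the true claim $(0;0,0)$. In round $t$, simultaneously
for all $i<n$, we apply the step to \emph{all} claims of level $i$ that exist
at the start of the round. The output is appended to the list for level $i+1$.
No claim is ever removed. Each step has at most $t$ inputs.

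Let $W_r$ consist of the transcripts that pass all checks and make all claims
of level $n$ true. For fixed $r$, the point $u$ of every claim is independent
of the transcript, and its entries $x,y$ are affine functions of the
transcript. Since $f_n$ can be evaluated, $W_r$ is defined by affine equations
that can be computed in polynomial time. Lemma~\ref{lem:step} gives (a).

Call $w_{\le t}$ lucky if some step of round $t$ has a false input claim,
passes its checks, and has a true output claim. Lemma~\ref{lem:step} and a
union bound over the levels give (b).

For (c), note that level $0$ holds a false claim from the start. Suppose that
level $i<n$ holds a false claim before round $t$, and that $w_{\le t}$ is not
lucky. Then level $i+1$ holds a false claim after round $t$, and in all later
rounds. So $n$ prefixes that are not lucky would put a false claim in level
$n$, contrary to $w\in W_r$.
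\end{pf}

Taking $T=n$ and $S=2n$ already shows that every language in $\pspace$ has a
public-coin interactive proof, with perfect completeness, whose verifier only
checks linear equations in the prover's messages.

\section{Proof System}
\label{sect:proof-system}

We now pass to affine games of constant type that are sound against lists. We
need two tools, both proved in the appendix. The first is a linear PCP of
proximity. For $p=2$ such PCPs are known~\cite{bghsv}, and the proof for
general $p$ uses standard techniques.

\begin{theorem}
\label{thm:pcpp}
There are constants $q_0$ and $0<\kappa\le1$ and a polynomial-time algorithm
with the following behavior. Given linear equations with solution set
$W\subseteq\F^N$, it outputs a set $\Omega\supseteq[N]$ and a list of
\emph{local checks}, each an affine condition on $q_0$ coordinates of a vector
$z\in\F^\Omega$. Every member of $W$ extends to a vector that passes all the
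checks. Every $z\in\F^\Omega$ fails at least a fraction
$\kappa\cdot\dist(z|_{[N]},W)$ of them.
\end{theorem}

The second tool concerns a randomized procedure that assigns values to tuples
of coordinates. It says that the values given to a random initial part of the
tuple almost determine a single global assignment.

\begin{lemma}
\label{lem:context}
Let $\mu$ be a distribution on a finite set $\Omega$, and let $J\ge1$. Let
$X\sim\mu^{2J}$ and $a\in\F^{2J}$ be jointly distributed so that the pairs
$(X_i,a_i)$ are exchangeable. Then there are vectors $z_{C,\tau}\in\F^\Omega$,
for $0\le j<J$, $C\in\Omega^j$ and $\tau\in\F^j$, with the following property.
Choose $j\in\{0,\dots,J-1\}$ uniformly and $C\sim\mu^j$. Draw $(X,a)$ and
$(X',a')$ independently, each conditioned on the tuple beginning with $C$. Then
$$\Pr\bigl[\,a_{\le j}=a'_{\le j}\ \text{ and }\
a_{j+1}\ne z_{C,a_{\le j}}(X_{j+1})\,\bigr]\le 3/\sqrt J .$$
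\end{lemma}

\begin{theorem}
\label{thm:list}
For every $\ell$ there are constants $s,q$ and a polynomial-time algorithm that
maps $\Phi$ to an affine game $G$ of type $(s,q)$. If $\Phi$ is true, then $G$
is true. If $\Phi$ is false, then the $\ell$-list value of $G$ is at most
$1/2$.
\end{theorem}

\begin{pf}
Put $\gamma=1/(16\ell)$, $\eta=\gamma/16$ and $k=2\ell/\gamma$. Choose a
constant $R$ so large that $\xi=e^{-R/128}$ satisfies
$$\xi\le\gamma,\qquad k^2\xi\le1,\qquad\text{and also}\qquad
(1-\kappa\eta)^R\le\gamma .$$
Put $Q=(q_0+1)R$, and choose a constant $J$ with $3Q\ell^2/\sqrt J\le1/8$.
Apply Theorem~\ref{thm:base} with $T=n/\gamma$ and $S=8kT$.

Let $\enc$ be a linear code for transcripts, of polynomial length $N$ and
distance at least $1/3$. A Reed--Solomon code concatenated with the Hadamard
code will do. We encode a prefix by first padding it with zeros. For a play $r$
of the protocol, apply Theorem~\ref{thm:pcpp} to the affine space
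$$W'_r=\bigl\{(\enc(w_{\le1}),\dots,\enc(w_{\le T})):w\in W_r\bigr\}
\subseteq\F^{[T]\times[N]} .$$
This gives local checks on a set $\Omega\supseteq[T]\times[N]$. By padding, we
may assume that $\Omega$ does not depend on $r$.

A \emph{probe} consists of $R$ local checks, a round $t\in[T]$, and a tuple
$y\in[N]^R$, all chosen uniformly and independently. Its \emph{coordinates}
$x_1,\dots,x_Q\in\Omega$ are those read by the checks, followed by
$(t,y_1),\dots,(t,y_R)$. Let $\mu$ be the distribution of $x_i$ for a random
probe and a uniform $i\in[Q]$.

\paragraph{The game.}
In each round $t\le T$, the prover assigns a value $B_t(y)\in\F^R$ for every
$y\in[N]^R$, and Nature draws $r_t$. The prover then assigns a value
$A(X)\in\F^{2J}$ for every $X\in\Omega^{2J}$. Finally, Nature makes the
following independent choices.
\begin{itemize}
\item It chooses $j\in\{0,\dots,J-1\}$ and a \emph{context} $C\sim\mu^j$.
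\item It chooses a probe, and one further coordinate $x_0\sim\mu$.
\item For each $i=0,\dots,Q$, it extends $(C,x_i)$ to a tuple
$X^i\in\Omega^{2J}$ by fresh samples from $\mu$, and it chooses a uniform
permutation $\pi_i$ of the $2J$ places.
\end{itemize}
The test reads $B_t(y)$ and the $Q+1$ variables $A(\pi_iX^i)$. Write
$a^i=\pi_i^{-1}A(\pi_iX^i)$. The test requires that:
\begin{enumerate}
\item the vectors $a^0,\dots,a^Q$ agree in their first $j$ places;
\item the values $a^1_{j+1},\dots,a^Q_{j+1}$, taken as the values of
$x_1,\dots,x_Q$, pass the $R$ local checks; and
\item the last $R$ of these values form the vector $B_t(y)$.
\end{enumerate}
These conditions are affine. After padding the values to a common length $s$,
the game has type $(s,Q+2)$.

\paragraph{Completeness.}
If $\Phi$ is true, the prover follows Theorem~\ref{thm:base}(a) and sets
$B_t(y)=\enc(w_{\le t})|_y$. It then extends the resulting member of $W'_r$ to
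a vector $z$ that passes all local checks, and sets $A(X)=z|_X$. This wins
every play.

\paragraph{Each round has few candidates.}
Now let $\Phi$ be false and fix an $\ell$-list strategy. From here on, $B_t(y)$
and $A(X)$ denote lists, which we may assume to be non-empty. Say that $y$
\emph{supports} a prefix $w_{\le t}$ if some entry of $B_t(y)$ differs from
$\enc(w_{\le t})|_y$ in at most $R/8$ places. Call $w_{\le t}$ a
\emph{candidate} if a fraction at least $\gamma$ of all $y$ support it.

There are fewer than $k$ candidates in each round. For suppose that there are
$k$. A random $y$ supports at least $k\gamma=2\ell$ of them in expectation.
Call two of them \emph{close on $y$} if their encodings, restricted to $y$,
differ in at most $R/4$ places. By Hoeffding's inequality, a given pair is
close with probability at most $\xi$. Two candidates supported by the same
entry are close, so the number supported by $y$ is at most $\ell$ plus the
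number of close pairs. Its expectation is at most $\ell+k^2\xi/2<2\ell$, a
contradiction.

The candidates of round $t$ are determined by $r_1,\dots,r_{t-1}$. By
Theorem~\ref{thm:base}(b), the probability that some candidate of some round is
lucky is at most $kT/S=1/8$. For the rest of the proof, fix
$r=(r_1,\dots,r_T)$ for which no candidate is lucky. This fixes all lists.

\paragraph{A fixed vector rarely passes a probe.}
Say that $z\in\F^\Omega$ \emph{passes} a probe if it passes the $R$ local checks
and $(z(t,y_1),\dots,z(t,y_R))\in B_t(y)$. We claim that every $z$ passes a
random probe with probability at most $4\gamma=1/(4\ell)$.

If $z$ fails a fraction at least $\kappa\eta$ of the local checks, the
probability is at most $(1-\kappa\eta)^R\le\gamma$. Otherwise there is a
transcript $w\in W_r$ such that the blocks $z(t,\cdot)$ have average distance
less than $\eta$ from the codewords $\enc(w_{\le t})$. The distance exceeds
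$1/16$ for a fraction at most $16\eta=\gamma$ of the rounds. By
Theorem~\ref{thm:base}(c), $w_{\le t}$ is a candidate for a fraction at most
$n/T=\gamma$ of the rounds. Consider any other round $t$. If $z$ passes, then
either $z(t,\cdot)$ and $\enc(w_{\le t})$ differ in more than $R/8$ places of
$y$, or $y$ supports $w_{\le t}$. The first event has probability at most
$\xi\le\gamma$ by Hoeffding's inequality, and the second has probability less
than $\gamma$. This proves the claim.

\paragraph{The last table gives few vectors.}
Given $X\sim\mu^{2J}$, choose a uniform permutation $\pi$ and a uniform entry of
$A(\pi X)$, and apply $\pi^{-1}$ to that entry to obtain $a$. The pairs
$(X_i,a_i)$ are exchangeable. Let $z_{C,\tau}$ be the vectors given by
Lemma~\ref{lem:context}.

For $i\in[Q]$, let $\mathcal{E}_i$ be the event that there are entries
$a^0\in\pi_0^{-1}A(\pi_0X^0)$ and $a^i\in\pi_i^{-1}A(\pi_iX^i)$ that have the
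same first $j$ values $\tau$ and satisfy $a^i_{j+1}\ne z_{C,\tau}(x_i)$. When
$\mathcal{E}_i$ occurs, two uniformly chosen entries witness it with probability
at least $1/\ell^2$. For uniform $i\in[Q]$, the coordinate $x_i$ has
distribution $\mu$ and is independent of Nature's choices outside the probe. So
the lemma gives
$$\sum_{i=1}^Q\Pr[\mathcal{E}_i]\le 3Q\ell^2/\sqrt J\le1/8 .$$

Suppose that no $\mathcal{E}_i$ occurs and that the strategy wins. Let $\tau$
be the common value of the winning entries on the context. Then
$a^i_{j+1}=z_{C,\tau}(x_i)$ for all $i\in[Q]$, so $z_{C,\tau}$ passes the
probe. Moreover, $\tau$ begins an entry of $\pi_0^{-1}A(\pi_0X^0)$. Thus
$z_{C,\tau}$ is one of at most $\ell$ vectors that are determined by $j$, $X^0$
and $\pi_0$, which are independent of the probe. By the claim, one of these
vectors passes with probability at most $1/4$.

In total, the strategy wins with probability at most $1/8+1/8+1/4=1/2$.
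\end{pf}

\section{Substitution}
\label{sect:substitution}

This section converts soundness against lists into a small agreement value. We
use two operations on affine games. In both, different copies of a game use
independent draws of Nature.

\begin{definition}
The \emph{repetition} $H^M$ consists of $M$ copies of $H$, played one after
another. Its test concatenates the $M$ tuples of variables and takes the product
of the $M$ affine spaces.
\end{definition}

\begin{lemma}
\label{lem:repeat}
If $H$ is true, so is $H^M$. For $\eta>0$, every strategy for $H^M$ scores more
than $\agr(H)+\eta$ with probability at most $1/(M\eta^2)$.
\end{lemma}

\begin{pf}
The first statement is clear. The score in $H^M$ is at most the average of the
scores in the copies. Given the earlier copies, each of these has expectation at
most $\agr(H)$. The differences between the scores and their conditional
expectations are orthogonal and bounded by $1$ in absolute value. Apply
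Chebyshev's inequality.
\end{pf}

\begin{definition}
Let $G$ and $H$ have types $(s,q)$ and $(s',q')$. The \emph{substitution}
$G[H]$ has type $(s+s',qq')$ and is played as follows. Nature's moves in $G$
stay in place. Each existential block of $G$ is replaced by a sequence of
complete copies $H_v$ of $H$, one for each variable $v$ of the block. The
variables of these copies take values in $\F^s\times\F^{s'}$.

Let $(v_1,\dots,v_q;L)$ be the test selected by the moves in $G$, and let
$(u_{v,1},\dots,u_{v,q'};L_v)$ be the test selected in $H_v$. The test of
$G[H]$ has the variable $u_{v_i,j}$ in slot $(i,j)$. Its affine space consists
of all tuples
$$\bigl((\sigma_i,\lambda^i_j)\bigr)_{i\in[q],\,j\in[q']}
\qquad\text{with}\quad\sigma\in L\quad\text{and}\quad
\lambda^i\in L_{v_i}\ \text{ for all } i .$$
\end{definition}

Informally, the prover must repeat the value of $v$ throughout a whole play of
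$H$. If it gives many different values, each of them is right in only a small
fraction of the slots.

\begin{lemma}
\label{lem:substitute}
If $G$ and $H$ are true, so is $G[H]$. Suppose that the $\ell$-list value of
$G$ is at most $1/2$, and that every strategy for $H$ scores more than $b$ with
probability at most $\delta$, where $b\ge1/\ell$. Then
$$\agr(G[H])\le b-\frac{b-1/\ell}{2q}+q\delta .$$
\end{lemma}

\begin{pf}
For the first statement, give every variable of $H_v$ the first component that
a winning strategy for $G$ gives to $v$. Use a winning strategy for $H$ in the
second components.

For the second statement, fix a strategy for $G[H]$. Let $b_v$ be the score of
the second components in $H_v$. Let $\Lambda_v$ be the set of values that occur
as first component in more than a fraction $1/\ell$ of the slots of the test of
$H_v$. Then $|\Lambda_v|<\ell$.

The set $\Lambda_v$ is determined before the next move of Nature in $G$. So once
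the draws in all copies of $H$ are fixed, the sets $\Lambda_v$ form an
$\ell$-list strategy for $G$. Hence the event $\mathcal{F}$ that $L$ misses
$\Lambda_{v_1}\times\dots\times\Lambda_{v_q}$ has probability at least $1/2$.

Next, fix instead the draws in $G$, which determine $v_i$, and the draws in all
copies other than $H_{v_i}$. The second components then form a strategy for
$H_{v_i}$. Hence the event $\mathcal{B}$ that $b_{v_i}>b$ for some $i$ has
probability at most $q\delta$.

Consider any member of the affine space of the test, given by $\sigma$ and
$\lambda^1,\dots,\lambda^q$. For each $i$, the assignment agrees with it in a
fraction at most $b_{v_i}$ of the slots $(i,j)$. If
$\sigma_i\notin\Lambda_{v_i}$, this fraction is also at most $1/\ell$, and in
the event $\mathcal{F}$ there is always such an $i$. Therefore the score is at
most
$$b-\frac{b-1/\ell}{q}\,\mathbf{1}_{\mathcal F}+\mathbf{1}_{\mathcal B} .$$
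Taking expectations proves the lemma.
\end{pf}

\begin{theorem}
\label{thm:agreement}
For every $\varepsilon>0$ there are constants $s,q$ and a polynomial-time
algorithm that maps $\Phi$ to an affine game $H$ of type $(s,q)$. If $\Phi$ is
true, then $H$ is true. If $\Phi$ is false, then $\agr(H)\le\varepsilon$.
\end{theorem}

\begin{pf}
Let $G$ be the game of Theorem~\ref{thm:list} for
$\ell=\lceil2/\varepsilon\rceil$, and let $q_1$ be its number of slots. Put
$\eta=\varepsilon/(16q_1)$, and choose a constant $M$ with
$q_1/(M\eta^2)\le\eta$. Define
$$H_0=G,\qquad H_{k+1}=G[H_k^M],\qquad \theta_k=1-2k\eta .$$
Output $H_k$ for the first $k$ with $\theta_k\le\varepsilon$. This $k$ is a
constant, so $H_k$ has constant type and polynomial size. If $\Phi$ is true,
all the games $H_k$ are true.

Let $\Phi$ be false. Clearly $\agr(H_0)\le\theta_0$. Suppose that
$\agr(H_k)\le\theta_k$ and $\theta_k>\varepsilon$. Apply
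Lemmas~\ref{lem:repeat} and~\ref{lem:substitute} with $b=\theta_k+\eta$. Since
$b-1/\ell\ge\varepsilon/2$, we obtain
$$\agr(H_{k+1})\le\theta_k+\eta-\frac{\varepsilon}{4q_1}+\eta=\theta_{k+1} .$$
\end{pf}

Theorem~\ref{thm:agreement} can be read as a statement about Label Cover, by the
correspondence in~\cite{dh}. At the end of the game the prover names a member of
$L$, and the verifier compares it with the variable in one random slot. Thus
PSPACE has two-query IOPs over a constant alphabet with affine projection tests,
perfect completeness and arbitrarily small constant soundness.

\section{Applications}
\label{sect:applications}

We can now prove the main theorem. The final test is H{\aa}stad's three-query
test~\cite{hastad01} with the Hadamard code in place of the long code, in the
manner of Khot~\cite{khot}.

\begin{theorem}
\label{thm:main}
For every prime $p$ and every $\varepsilon$ with $0<\varepsilon<1-1/p$, the
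problem $\gap(\lin_p,1/p+\varepsilon)$ is $\pspace$-complete. This holds even
when every equation has three distinct variables.
\end{theorem}

\begin{pf}
Membership follows from Observation~\ref{obs:basic}. For hardness, let $H$ be
the game of Theorem~\ref{thm:agreement} with $\varepsilon^2$ in place of
$\varepsilon$, and let $(s,q)$ be its type. Replace each variable $v$ of $H$ by
variables $B_v(y)$ over $\F$, one for each $y\in\F^s$, in the same block. After
the last move of $H$, add a block of variables $A(x)$ and $A'(x)$ over $\F$, for
$x\in\F^{sq}$.

Let $(v_1,\dots,v_q;L)$ be the test selected in $H$. If $L$ is empty, Nature
selects an equation on three fixed variables with a uniformly random right-hand
side. Otherwise, the circuit computes matrices $M_i$ and vectors $c_i$ such that
$$L=\{(M_1\alpha+c_1,\dots,M_q\alpha+c_q):\alpha\in\F^{sq}\} .$$
Nature draws $i\in[q]$, $x\in\F^{sq}$ and $y\in\F^s$, and the selected equation
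is
\begin{equation}
\label{eq:test}
A(x)+A'(-x-M_i^{\mathsf T}y)+B_{v_i}(y)=\langle y,c_i\rangle .
\end{equation}

Suppose that $H$ is true, and let $\sigma$ be the assignment produced by a
winning strategy. Set $B_v(y)=\langle y,\sigma(v)\rangle$. In the last block,
choose $\alpha$ with $\sigma(v_i)=M_i\alpha+c_i$ for all $i$, and set
$A(x)=A'(x)=\langle x,\alpha\rangle$. Then~(\ref{eq:test}) always holds.

Now suppose that $\agr(H)\le\varepsilon^2$, and fix a strategy for the new
formula. Let $Z$ be the difference between the two sides of the selected
equation. Then $\Pr[Z=0]=\frac1p\sum_\chi\E\chi(Z)$, where $\chi$ ranges over
the additive characters of $\F$. It suffices to show that
$|\E\chi(Z)|\le\varepsilon$ for each nontrivial $\chi$. Write
$$\chi(A(x))=\sum_\alpha\widehat A(\alpha)\,\chi(\langle x,\alpha\rangle),$$
and expand $A'$ and the tables $B_v$ in the same way. For each table, the
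squared absolute values of the coefficients sum to $1$.

Plays with $L=\emptyset$ contribute $0$ to $\E\chi(Z)$. For any other play of
$H$ and any $i$, orthogonality of characters gives
$$\E_{x,y}\chi(Z)=\sum_\alpha\widehat A(\alpha)\,\widehat{A'}(\alpha)\,
\widehat{B_{v_i}}(M_i\alpha+c_i) .$$
By the Cauchy--Schwarz inequality,
\begin{equation}
\label{eq:cs}
\Bigl|\E_{x,y}\chi(Z)\Bigr|^2\le\sum_\alpha|\widehat A(\alpha)|^2\,
|\widehat{B_{v_i}}(M_i\alpha+c_i)|^2 .
\end{equation}

Consider the randomized strategy for $H$ that gives $v$ the value $\beta$ with
probability $|\widehat{B_v}(\beta)|^2$. It respects the order of play, since the
table $B_v$ is in the block of $v$. Averaged over $i$, the right side
of~(\ref{eq:cs}) is the expected fraction of slots in which this strategy agrees
with the member of $L$ indexed by $\alpha$, where $\alpha$ is drawn with
probability $|\widehat A(\alpha)|^2$. This is at most the expected score on that
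play. Averaging over plays and using Jensen's inequality, we obtain
$|\E\chi(Z)|^2\le\agr(H)\le\varepsilon^2$.
\end{pf}

By Observation~\ref{obs:basic}, the constant $1/p$ cannot be lowered. By
Example~\ref{ex:bounded}, the number of alternations cannot be bounded unless
$\pspace=\bpp$.

\begin{corollary}
\label{cor:iop}
For every $\varepsilon>0$, every language in $\pspace$ has a public-coin IOP of
polynomial length, with perfect completeness and soundness $1/2+\varepsilon$,
whose verifier reads three bits of the prover's messages non-adaptively and
tests their parity.
\end{corollary}

\begin{pf}
This is the case $p=2$ of Theorem~\ref{thm:main}.
\end{pf}

\begin{corollary}
Let $\Gamma$ consist of the clauses with three literals. For every
$0<\varepsilon<1/8$, the problem $\gap(\Gamma,7/8+\varepsilon)$ is
$\pspace$-complete, even when each clause has three distinct variables.
\end{corollary}

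\begin{pf}
An equation over $\F_2$ on three variables is a conjunction of four clauses. Let
Nature choose one of them. A formula of value $\theta$ becomes a formula of
value $1-(1-\theta)/4$.
\end{pf}

Lastly, we turn to arbitrary constraint languages. A language has \emph{bounded
width} if its CSP is decided by a local consistency algorithm. We use the
following characterization, due to Barto and Kozik~\cite{bk14}; see
\cite{bkw,bop} for this formulation. If $\Gamma$ does not have bounded width,
then it \emph{pp-constructs} $\lin_p$ for some prime $p$. This means that there
are maps $g:\F_p\to D^k$ and $h:D^k\to\F_p$, and existentially quantified
conjunctions $\psi_b$ of equalities and constraints over $\Gamma$, such that
\begin{align*}
x+y+z=b&\ \Longrightarrow\ \psi_b(g(x),g(y),g(z)),\\
\psi_b(\bar x,\bar y,\bar z)&\ \Longrightarrow\ h(\bar x)+h(\bar y)+h(\bar z)=b .
\end{align*}

\begin{theorem}
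\label{thm:width}
If $\Gamma$ contains the equality relation and does not have bounded width, then
$\gap(\Gamma,\theta)$ is $\pspace$-complete for some $\theta<1$.
\end{theorem}

\begin{pf}
We reduce from $\gap(\lin_p,3/4)$. Replace each variable by $k$ variables over
$D$. After Nature has selected an equation with right-hand side $b$, let the
prover assign the quantified variables of $\psi_b$, and let Nature select one of
its conjuncts. A winning strategy, composed with $g$, extends to a winning
strategy for the new formula. Conversely, composing a strategy for the new
formula with $h$ gives a strategy for the old one, and some conjunct fails
whenever the selected equation fails. If each $\psi_b$ has at most $c$
conjuncts, we may therefore take $\theta=1-1/(4c)$.
\end{pf}

\section{Discussion}

\subsection{Comparison with other models}

The table lists proof systems that read three bits non-adaptively. The lower
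bounds in the first two rows assume $\np\not\subseteq\bpp$.

\begin{center}
\begin{tabular}{llll}
Rounds & Class & Completeness & Soundness\\ \hline
one \cite{zwick,hastad14} & $\np$ & $1$ & $5/8+\varepsilon$, and not below $5/8$\\
bounded (Example~\ref{ex:bounded}) & $\np$ & $1$ & not below $5/8$\\
one \cite{hastad01} & $\np$ & $1-\varepsilon$ & $1/2+\varepsilon$\\
polynomial (Corollary~\ref{cor:iop}) & $\pspace$ & $1$ & $1/2+\varepsilon$
\end{tabular}
\end{center}

A PCP for NP can reach $1/2+\varepsilon$ with perfect completeness if its three
queries are adaptive~\cite{glst}, but its test is then not a parity. Linear
tests with perfect completeness have recently been shown to be powerful against
entangled provers as well~\cite{linmip1,linmip2}. There, Gaussian elimination
fails because the variables need not commute. In our setting the variables are
ordinary field elements. A winning strategy is a solution of an exponentially
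large linear system, in which each variable has one copy for each history of
play.

Our verifier reads all of its own coins, as is usual for IOPs. The verifiers
of~\cite{cfls} read only constantly many coins, and the formulas of~\cite{chen}
list their extended constraints explicitly. We use the circuit to compute the
coefficients of the equations, and we do not claim Theorem~\ref{thm:main} for
those more restrictive input formats.

\subsection{Conclusions}

Under bounded alternation, sampling and Gaussian elimination distinguish true
quantified systems of linear equations from those of value below any constant
less than $1$. We have shown that under unbounded alternation, true systems
cannot be efficiently distinguished from those on which random play is nearly
optimal, unless PSPACE is easy.

Two questions arise from the proof. The first is whether the gap persists when
the selected equation depends on only logarithmically many universal variables,
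so that the formula can be written out explicitly. The second is whether
$x+y+z=b$ can be replaced by membership in the cosets of any fixed linear code
with dual distance at least three, again with the soundness of random play.

\appendix

\section{Proof of Theorem \ref{thm:pcpp}}

The proof follows the composition scheme of~\cite{almss}. It tests vanishing on
a grid as in~\cite{bs}, and it orders the grid by a linear map as
in~\cite{su}. We use two published tests.

\begin{theorem}[\cite{blr}]
\label{thm:blr}
If $A:\F^D\to\F$ satisfies $\Pr_{x,x'}[A(x)+A(x')\ne A(x+x')]\le\delta<1/6$,
then $A$ is within distance $2\delta$ of a linear function.
\end{theorem}

\begin{theorem}[\cite{fs}]
\label{thm:ldt}
There is a constant $c_0$ such that the following holds for every finite field
$\K$ with $|\K|\ge c_0d$. Let $A:\K^m\to\K$, and let $P_{x,x'}$, for
$x,x'\in\K^m$, be univariate polynomials of degree at most $d$. If
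$$\Pr_{x,x',t}[P_{x,x'}(t)\ne A(x+tx')]\le\delta\le1/10,$$
then $A$ is within distance $2\delta$ of a polynomial of total degree at most
$d$.
\end{theorem}

If also $\delta\le1/100$ and $|\K|\ge2d$, Theorem~\ref{thm:ldt} holds for maps
$A:\K^m\to\K^k$, with $4\delta$ in place of $2\delta$. Indeed, for each
$\lambda\in\K^k$ the function $\langle\lambda,A\rangle$ is within $2\delta$ of a
unique polynomial $F_\lambda$ of degree at most $d$. Distinct such polynomials
have distance at least $1/2>6\delta$, so $F_\lambda$ is linear in $\lambda$.
Write $F_\lambda=\langle\lambda,F\rangle$. At each point where $A$ and $F$
differ, at least half of all $\lambda$ detect the difference. Hence
$\dist(A,F)\le4\delta$.

A \emph{$(q,D)$-system} has \emph{input symbols} $w_1,\dots,w_N\in\F$,
\emph{auxiliary symbols} in $\F^D$, and a list of checks. Each check is an affine
condition on at most $q$ symbols. By elimination and padding, we may assume that
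it consists of exactly $qD+1$ equations. Let $\unsat(\mathcal S,w)$ be the least
fraction of failed checks over all values of the auxiliary symbols. Say that
$\mathcal S'$ \emph{refines} $\mathcal S$ if, for all $w$,
$$\unsat(\mathcal S,w)=0\ \Longrightarrow\ \unsat(\mathcal S',w)=0
\qquad\text{and}\qquad
\unsat(\mathcal S',w)\ge\frac{\unsat(\mathcal S,w)}{200q} .$$
In the next two lemmas $q$ is a constant and $\delta=1/(100q)$.

\begin{lemma}
\label{lem:rm}
A $(q,D)$-system can be refined, in polynomial time, to a
$(3q+4,(\log 2D)^{O(1)}+O(1))$-system.
\end{lemma}

\begin{pf}
Let $\HH$ be the smallest extension of $\F$ with $|\HH|\ge\log_2(qD+1)$. Let $m$
be least with $|\HH|^m>qD+1$, and put $d=2m|\HH|$. Then $m\le|\HH|+1$, so
$d\le|\HH|^4$. Hence some extension $\K$ of $\HH$ of constant degree has
$|\K|\ge\max(c_0,8)\,d$, and $|\K|^m$ is polynomial in $D$.

For $h\in\HH^m$, let $e_h$ be the polynomial of individual degrees less than
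$|\HH|$ that is $1$ at $h$ and $0$ elsewhere on $\HH^m$. Index the coordinates of
an auxiliary symbol $a$ by distinct nonzero points of $\HH^m$, and put
$\tilde a=\sum_ha(h)e_h$. Let $M$ be a matrix over $\HH$ that permutes the
nonzero points of $\HH^m$ in a single cycle. Multiplication by a generator of
the field of order $|\HH|^m$ is such a map. It is invertible on $\K^m$. Fix a
nonzero $h_0\in\HH^m$.

\paragraph{A polynomial identity.}
Let $\tau$ be a check with auxiliary symbols $a_1,a_2,\dots$. Index its
equations by distinct points of $\HH^m$. For $y\in\K^m$, add the equations with
the weights $e_h(y)$. The result has the form
\begin{equation}
\label{eq:sum}
\sum_i\sum_hc_i(h)\,a_i(h)=b ,
\end{equation}
where $c_i(h)\in\K$, and $b\in\K$ is an affine function of the input symbols of
$\tau$. Put $\tilde c_i=\sum_hc_i(h)e_h$, and consider the identity
\begin{equation}
\label{eq:identity}
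\sum_i\tilde c_i(x)\,\tilde a_i(x)-b\,e_{h_0}(x)
=u(Mx)-u(x)+\sum_{j=1}^mg_j(x)\,(x_j^{|\HH|}-x_j) .
\end{equation}

If~(\ref{eq:sum}) holds, then~(\ref{eq:identity}) holds for some polynomials
$u,g_1,\dots,g_m$ of degree at most $d$. To see this, note that the left side
vanishes at $0$ and sums to zero along the cycle of $M$. Its partial sums define
a function $u$ on $\HH^m$ such that the left side equals $u(Mh)-u(h)$ for all
$h\in\HH^m$. Extend $u$ to $\sum_hu(h)e_h$, and obtain the $g_j$ by division.
Conversely, suppose that~(\ref{eq:identity}) holds with arbitrary polynomials
$F_i$ in place of the $\tilde a_i$. Summing over $\HH^m$ shows that the values
$F_i(h)$ satisfy~(\ref{eq:sum}).

\paragraph{The new system.}
We represent each polynomial $\tilde a$, and for each pair $(\tau,y)$ the map
$(u,g_1,\dots,g_m)$, by two tables of symbols. The \emph{point table} gives its
value at each point of $\K^m$. The \emph{line table} gives, for each $x,x'$, the
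$d+1$ coefficients of its restriction to the line $x+tx'$. Each new symbol has
dimension at most $(d+1)(m+1)\log_p|\K|$ over $\F$.

There is one new check for each tuple $(\tau,y,x,x',t)$. For each of the at most
$q+1$ maps involved in $(\tau,y)$, it compares the line table with the point
table at $x+tx'$. It also tests~(\ref{eq:identity}) at $x$, using the point
tables at $x$ and $Mx$. These conditions are affine over $\F$ and involve at
most $3q+4$ symbols. If all old checks pass, the intended tables pass all new
checks.

\paragraph{Soundness.}
Fix values for the new symbols. For each old auxiliary symbol $a$, let $F_a$ be
a polynomial of degree at most $d$ nearest to its point table. Fix an
$\F$-linear map $\varphi:\K\to\F$ with $\varphi(1)=1$, and decode
$a(h)=\varphi(F_a(h))$.

Suppose that the decoded assignment fails $\tau$. The equations of $\tau$ have
coefficients in $\F$, so the values $F_a(h)$ also violate one of them. They then
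violate~(\ref{eq:sum}) for a fraction at least $1-d/|\K|\ge1/2$ of all $y$. Fix
such a $y$, and suppose that a fraction less than $\delta$ of the checks
$(\tau,y,\cdot,\cdot,\cdot)$ fail. By Theorem~\ref{thm:ldt}, the point table of
each $a_i$ is within $2\delta$ of $F_{a_i}$, and the point table of $(\tau,y)$ is
within $4\delta$ of a polynomial map of degree at most $d$. For these
polynomials the two sides of~(\ref{eq:identity}) are distinct and have degree at
most $2d$. So the test of~(\ref{eq:identity}) fails with probability at least
$$1-2d/|\K|-2q\delta-8\delta>\delta ,$$
a contradiction. Thus a fraction at least $\delta/2$ of the checks derived from
$\tau$ fail, as required.
\end{pf}

\begin{lemma}
\label{lem:had}
A $(q,D)$-system can be refined to a $(4q,1)$-system, in time polynomial in its
size and in $p^{qD}$.
\end{lemma}

\begin{pf}
Replace each auxiliary symbol $a$ by a table $A:\F^D\to\F$, intended to be
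$x\mapsto\langle x,a\rangle$. A new check is specified by an old check $\tau$, a
choice of coefficients for a linear combination $\sum_i\langle c_i,a_i\rangle=b$
of its equations, and two points $x,x'\in\F^D$. It requires
$$A_i(x)+A_i(x')=A_i(x+x')\ \text{ for all } i,\qquad
\sum_i\bigl(A_i(x+c_i)-A_i(x)\bigr)=b .$$
If the old checks pass, the intended tables pass the new ones.

For soundness, decode each table to a nearest linear function. Suppose that the
decoded assignment fails $\tau$, while a fraction less than $\delta$ of the
checks derived from $\tau$ fail. By Theorem~\ref{thm:blr}, each $A_i$ is within
$2\delta$ of its decoding. The decoded assignment violates a random combination
with probability at least $1/2$. So the last equation fails with probability at
least $1/2-4q\delta>\delta$, a contradiction.
\end{pf}

\begin{pf} (Theorem~\ref{thm:pcpp})
Start with one auxiliary symbol $a\in\F^N$ and $N$ checks, of which the $i$th
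requires $a\in W$ and $a_i=w_i$. This is a $(2,N)$-system $\mathcal S$ with
$\unsat(\mathcal S,w)=\dist(w,W)$. Two applications of Lemma~\ref{lem:rm} make
the dimension $D$ of the symbols polynomial in $\log\log N$. Then $p^{qD}$ is
bounded by a polynomial in $N$, and Lemma~\ref{lem:had} completes the proof.
\end{pf}

\section{Proof of Lemma \ref{lem:context}}

\begin{pf}
For $C\in\Omega^j$, $x\in\Omega$, $\tau\in\F^j$ and $b\in\F$, define
\begin{align*}
P_C(\tau)&=\Pr[a_{\le j}=\tau\mid X_{\le j}=C],\\
P_{C,x}(\tau,b)&=\Pr[a_{\le j}=\tau,\ a_{j+1}=b\mid X_{\le j}=C,\ X_{j+1}=x],\\
P'_{C,x}(\tau)&=\textstyle\sum_bP_{C,x}(\tau,b) .
\end{align*}
Conditioning events of probability zero can be ignored. Let $z_{C,\tau}(x)$ be a
value $b$ that maximizes $P_{C,x}(\tau,b)$, and put
$$e_{C,x}(\tau)=P'_{C,x}(\tau)-\max_bP_{C,x}(\tau,b) .$$
We regard these functions as Euclidean vectors. All expectations below are over
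$C\sim\mu^j$ and $x\sim\mu$. For fixed $j$, the probability to be bounded is
$\E\langle P_C,e_{C,x}\rangle$.

Put $c_j=\E\|P_C\|^2$ for $0\le j\le J$, and $v_j=\E\|P'_{C,x}-P_C\|^2$ for
$j<J$. We first show that $v_j\le1/J$. Fix $C$, and let $\Psi$ be the conditional
distribution of $a_{\le j}$ given $X$. This is a vector of norm at most $1$ that
depends on the independent coordinates $X_{j+1},\dots,X_{2J}$. The functions
$\E[\Psi\mid X_i]-\E\Psi$, for $i>j$, are projections of $\Psi$ onto mutually
orthogonal subspaces. By exchangeability they have equal norms. By Bessel's
inequality, each has squared norm at most $1/(2J-j)\le1/J$. The function for
$i=j+1$ is $P'_{C,x}-P_C$.

Next, $\sum_bP_{C,x}(\tau,b)^2\le P'_{C,x}(\tau)\max_bP_{C,x}(\tau,b)$ for every
$\tau$. Therefore
$$\E\langle P'_{C,x},e_{C,x}\rangle\le\E\|P'_{C,x}\|^2-\E\|P_{C,x}\|^2
=c_j+v_j-c_{j+1} .$$
Since $\|e_{C,x}\|\le1$, the Cauchy--Schwarz inequality gives
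$$\E\langle P_C,e_{C,x}\rangle\le c_j-c_{j+1}+v_j+\sqrt{v_j} .$$
Average over $0\le j<J$. The differences telescope, and $c_0=1$, so the result
is at most $2/J+1/\sqrt J\le3/\sqrt J$.
\end{pf}

\end{document}
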